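\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\X}{\overline{X}}

\begin{document}

\title[On integer points on affine cubic surfaces]{On integer points of bounded height on cubic surfaces in $\A^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible cubic surface in $\A^3$, other than a cylinder, contains $O(B^{1+\eps})$ integer points of height at most $B$, with a constant depending on the surface. This is the non-uniform affine dimension growth conjecture for surfaces in its remaining degree. Away from lines we save a power of $B$, under a condition on the mixed homogeneity of the singularities at infinity.
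\end{abstract}

\maketitle

\section{Introduction}

Our subject is the basic question of how many integer points of height at most $B$ can lie on a surface $f(x_1,x_2,x_3)=0$, where $f$ is an irreducible polynomial of degree $d$.

General answers begin with the determinant method of Bombieri and Pila \cite{BP}, from which Pila \cite{Pila} deduced the bound $O(B^{1+1/d+\eps})$. This is essentially attained by some cylinders, and the affine dimension growth conjecture predicts $O(B^{1+\eps})$ once cylinders are excluded. It was formulated, for hypersurfaces with absolutely irreducible leading form, by Browning, Heath-Brown and Salberger \cite{BHS}, who proved it for $d\ge6$. Salberger \cite{Sal23} reached $d\ge4$, and Vermeulen \cite{Ver} removed the condition on the leading form (see also \cite{CDHNV}). For $d=3$ these methods give the exponent $2/\sqrt3=1.154\ldots$, which Binyamini, Cluckers and Kato \cite{BCK} have with a power of $\log B$ in place of $B^\eps$. Salberger's refinement of the method for cubics \cite{Sal15} still leaves an excess of $1/7$. For projective cubics the conjectured exponent was obtained in \cite{Sal23}, with a constant depending on the variety, and the recent preprint \cite{DG3} proves the projective conjecture in degree three over number fields. These last results concern homogeneous equations; we refer to \cite{BPW} for a survey.

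Our aim is to reach the exponent $1$ for every affine cubic surface which is not a cylinder. To our knowledge this was open even for a fixed general cubic polynomial. The bounds quoted for $d\ge4$ are uniform in the coefficients of $f$, and ours is not. What we prove is thus the affine counterpart, for surfaces, of Salberger's non-uniform theorem. The uniform statement remains open.

Two ideas from elsewhere enter the proof. The first is that large integer points of a fixed surface lie very close to its curve at infinity. Heath-Brown \cite{HB09} used this for equations $F(x)=N$ with $F$ a nonsingular form, where the direction of a solution is within $O(B^{-d})$ of the curve $F=0$. For general $f$ that distance is of order $B^{-1}$, and we apply the real-analytic determinant method (cf.\ \cite{Mar}) on the surface itself. The second idea comes from work of Dendrinos and Zimmermann \cite{DZ} on $L^p$-improving for averages over graphs of mixed homogeneous polynomials. They decompose dyadically about a degenerate point, rescale each piece, combine on it a two-dimensional estimate with one of a one-dimensional nature, and sum, with the homogeneous distance governing the outcome. A cubic surface tangent to the plane at infinity is locally a perturbed graph of this kind. We follow their scheme with two counting estimates in place of the two operator bounds. Without the rescaling our argument would miss the exponent $1$.

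\section{Statements of results}

Let $f\in\Z[x_1,x_2,x_3]$ have degree $d\ge3$ and be irreducible over $\Q$. We write $F$ for its leading form, $F_{d-1}$ for its homogeneous part of degree $d-1$, and $\bar f(x_0,x)=x_0^df(x/x_0)$. These define the surface $X\subset\A^3$, its closure $\X\subset\PP^3$ and the \emph{curve at infinity} $C=\{F=0\}$. A point of $C$ is singular on $\X$ precisely when it is singular on $C$ and $F_{d-1}$ vanishes there. We call $X$ a \emph{cylinder} if $f$ is a polynomial in two rational linear forms. With $|x|=\max_i|x_i|$ and $B\ge2$, let
\[
N(B)=\#\{x\in\Z^3:\ f(x)=0,\ |x|\le B\},
\]
and let $N^\circ(B)$ count those of these points which lie on no line contained in $X$.

Suppose that $d=3$ and that $C$ is reduced. If $P$ is a singular point of $C$, then in suitable linear coordinates $P=(1:0:0)$ and
\begin{equation}\label{principal}
F(1,u,v)=p(u,v)+\text{terms of higher weight}.
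\end{equation}
Here $u,v$ have weights $\kappa_1,\kappa_2$, the polynomial $p$ is mixed homogeneous of weight one, and $\nabla p$ vanishes only at the origin. The weights are
\[
(\tfrac12,\tfrac12),\qquad(\tfrac13,\tfrac12),\qquad(\tfrac14,\tfrac12),\qquad(\tfrac13,\tfrac13)
\]
for a node, a cusp, a point of tangency of a line and a conic, and a triple point. As in \cite{DZ}, we call $1/(\kappa_1+\kappa_2)$ the \emph{homogeneous distance}. Its values are $1$, $6/5$, $4/3$ and $3/2$. We let $h(C)$ be its maximum over the singular points, with $h(C)=1$ if there are none.

We will use two known bounds for curves. The first is \cite[Theorem A]{Pila}. Irreducibility of curves is understood over $\overline\Q$, and a \emph{parabola} is an irreducible conic with only one point at infinity.

\begin{proposition}[{\bf Pila}]\label{pila}
An irreducible curve of degree $\delta$ in $\A^3$ contains $O_{\delta,\eps}(B^{1/\delta+\eps})$ integer points with $|x|\le B$.
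\end{proposition}

\begin{proposition}[{\bf Heath-Brown}]\label{conic}
An irreducible conic in $\A^3$ which is not a parabola contains $O_\eps(B^\eps)$ integer points with $|x|\le B$.
\end{proposition}

The second is essentially \cite[Theorem 3]{HB97}. Indeed, if there are five such points, then a coordinate projection of the conic has an integer equation with coefficients $B^{O(1)}$. Completing squares gives $U^2-DV^2=n$ with $Dn\ne0$ and all quantities of size $B^{O(1)}$, which has $O_\eps(B^\eps)$ solutions.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $f$ be an irreducible cubic polynomial such that $X$ is not a cylinder. Then, for every $\eps>0$,
\begin{equation}\label{dg}
N(B)=O_{f,\eps}(B^{1+\eps}).
\end{equation}
Moreover,
\begin{itemize}
\item[(a)] if $C$ is nonsingular, then $N^\circ(B)=O_{f,\eps}(B^{15/16+\eps})$,
\item[(b)] if $\X$ is nonsingular along $C$, and $C$ is reduced with $h(C)\le6/5$, then $N^\circ(B)=O_f(B^{39/40})$.
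\end{itemize}
\end{theorem}

Together with \cite{Ver}, this gives \eqref{dg} for every irreducible surface in $\A^3$ of degree at least three which is not a cylinder. In parts (a) and (b) the surface contains finitely many lines unless it is a cone, so that we obtain an asymptotic formula $N(B)=cB+O(B^{39/40})$ with $c\ge0$. The simplest part of the argument also applies in higher degree.

\begin{theorem}\label{high}
Let $d\ge3$ and let $C$ be nonsingular. The points counted by $N(B)$ lie on $O_{f,\eps}(B^{9/(4d)+\eps})$ curves in $X$ of degree $O_{f,\eps}(1)$. Those which lie on no curve in $X$ of degree at most $d-2$ number
\[
O_{f,\eps}\big(B^{\frac{9}{4d}+\frac1{d-1}+\eps}\big).
\]
\end{theorem}

For comparison, the uniform method of Heath-Brown \cite{HB02} requires $B^{2/\sqrt d+\eps}$ curves, and both exponents above are smaller than $2/\sqrt d$ when $d\ge4$. If $\X$ is nonsingular, the excluded curves are finite in number, by Colliot-Th\'el\`ene's appendix to \cite{HB02}. For the special equations $F(x)=N$, Heath-Brown \cite{HB09} has the exponent $9/10$, which is better than that of part (a), and the exponent $10/d$ for large $d$.

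The following lemma, proved in the last section, controls the curves of low degree.

\begin{lemma}\label{geometry}
Let $f$ be an absolutely irreducible cubic, and suppose that no rational point of $C$ is singular on $\X$.
\begin{itemize}
\item[(i)] Either $X$ contains finitely many lines, or $C$ is nonsingular and $f(x)=F(x-a)$ for some $a\in\Q^3$.
\item[(ii)] If $x_1$ divides $F$, then the quadratic part of $f(k,x_2,x_3)$ is a nondegenerate binary form for all but at most two values of $k$.
\item[(iii)] If $X$ contains finitely many lines, and $C$ is reduced with no triple point, then $X$ contains finitely many parabolas defined over $\Q$.
\end{itemize}
\end{lemma}

We write $Y\lsm Z$ for $Y=O(Z)$, and $Y\sim Z$ for $Y\lsm Z\lsm Y$. Constants may depend on $f$ and on the small parameters $\eps$ and $\eta$. A change of variables in $\mathrm{GL}_3(\Z)$ alters heights by a bounded factor, and we make such changes freely.

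Section \ref{nec} shows that \eqref{dg} is sharp. Section \ref{prelim} contains the estimate for a single rescaled piece. In Section \ref{smooth} we prove Theorem \ref{high} and part (a), and in Section \ref{mild} we prove part (b). The remaining cases of \eqref{dg} are more elementary and occupy Sections \ref{singular} and \ref{reducible}. We end with the proof of Lemma \ref{geometry} and a discussion of the role of $h(C)$.

\section{Necessary conditions}\label{nec}

\begin{lemma}
In \eqref{dg} one cannot lower the exponent $1$, admit cylinders, or take $\eps=0$.
\end{lemma}

\begin{proof}
The surface $x_1^3+x_2^3+x_3^3=1$ contains the points $(n,-n,1)$, so $N(B)\gtrsim B$. The cylinder $x_2=x_1^3$ has $N(B)\sim B^{4/3}$. The surface $x_3=x_1^3+x_1x_2$ is not a cylinder, and each pair with $1\le x_1\le(B/2)^{1/3}$ and $|x_2|\le B/(2x_1)$ gives a point of height at most $B$ on it. Hence $N(B)\gtrsim B\log B$.
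\end{proof}

\section{A preliminary estimate}\label{prelim}

In this section $f$ is absolutely irreducible. Fix real linear coordinates $(y_1,y_2,y_3)$ on $\R^3$ and put
\[
t=\frac1{y_1},\qquad u=\frac{y_2}{y_1},\qquad v=\frac{y_3}{y_1},\qquad g(t,u,v)=y_1^{-d}f(x).
\]
Thus $g$ is a polynomial, and $t=0$ is the plane at infinity.

Let $Q$ be large and let $Q^{-1}\lsm\rho,\sigma\le1$, with $\sigma$ a power of $2$. We allow $\rho<1$ only when $d=3$ and the point $(1:0:0)$ is singular on $C$ but not on $\X$, with \eqref{principal} holding. A \emph{piece} is a set $S$ of integer points of $X$, with $|x|\sim|y_1|\sim Q$, whose rescaled coordinates
\begin{equation}\label{rescale}
\big(\rho^{-1}t,\ \rho^{-\kappa_1}u,\ \rho^{-\kappa_2}v\big)
\end{equation}
are, in some fixed order, of the form $(s_1,s_2,\phi(s_1,s_2))$. Here $(s_1,s_2)$ ranges over an axis-parallel rectangle $R_0\subset\{|s_1|+|s_2|\lsm1\}$ whose second side is $\lsm\sigma$, and $\phi$ is smooth on $R_0$, each of its derivatives being bounded independently of $Q,\rho,\sigma$. We set
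\begin{equation}\label{HV}
\kappa=\kappa_1+\kappa_2,\qquad H=Q\rho^{(2+3\kappa)/9},\qquad V=Q^4\rho^{1+\kappa}.
\end{equation}
When $\rho=1$ the weights play no role.

For $j\ge0$ let $w_j=2^{-j}$ and $w_j'=\min\{w_j,\sigma\}$. Cut the sides of $R_0$ into $1/w_j$ and $\sigma/w_j'$ equal parts. This gives $\sigma/(w_jw_j')$ rectangles of \emph{generation} $j$, with sides $\lsm w_j$ and $\lsm w_j'$, and each generation refines the previous one. For such a rectangle $R$, let $S(R)$ be the set of points of $S$ with $(s_1,s_2)\in R$.

The first estimate places $S(R)$ on a curve. Its proof follows \cite{BP,HB02}.

\begin{lemma}\label{det}
Let $\eta>0$, let $Q$ be large in terms of $\eta$, and suppose that $w_J\ge Q^{-2}$ and
\begin{equation}\label{threshold}
\Big(\log\frac1{w_J}\,\log\frac1{w_J'}\Big)^{1/2}\ge\frac{3}{2\sqrt d}\log H+\eta\log Q.
\end{equation}
If $R$ has generation $J$, then $S(R)$ lies on a curve in $X$ of degree $O_\eta(1)$.
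\end{lemma}

\begin{proof}
Let $k$ be a large integer. Modulo multiples of $\bar f$, the forms of degree $k$ make up a space of dimension
\[
n=\binom{k+3}{3}-\binom{k-d+3}{3}=\frac{dk^2}{2}+O(k).
\]
Fix a basis consisting of monomials in $x_0,\dots,x_3$. It suffices to show that a nontrivial combination of them vanishes at $(1,x)$ for all $x\in S(R)$. If there is none, then the determinant of their values at some $n$ points of $S(R)$ is a nonzero integer. Let $m_1,\dots,m_n$ be a second basis, consisting of monomials in $x_0,y_1,y_2,y_3$, and let $D$ be the determinant of its values at the same points. The change of basis does not depend on the points, so $|D|\gtrsim_k1$.

On $S$ we have
\[
x_0^ay_1^by_2^cy_3^e=y_1^k\,\rho^{a+\kappa_1c+\kappa_2e}\,\psi(s_1,s_2),
\]
where $\psi$ has bounded derivatives. Let $\psi_i$ correspond to $m_i$ in this way. If $\rho=1$, any choice of the $m_i$ will do. If $\rho<1$, then $\bar f$ contains $x_0y_1^2$ but none of $y_1^3$, $y_1^2y_2$, $y_1^2y_3$. Hence $x_0y_1^2$ is its leading monomial in a lexicographic order, and we may take for the $m_i$ the monomials with $a=0$, $b=0$ or $b=1$. Each of these three families has $k^2/2+O(k)$ members, and they overlap in $O(k)$. Summing over the basis, the exponents $a,c,e$ total $k^3/3$, $k^3/2$, $k^3/2$, up to $O(k^2)$. Since $kn=3k^3/2+O(k^2)$, in both cases
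\begin{equation}\label{D1}
|D|\lsm_k H^{kn}Q^{O(n)}\,\big|\det\big(\psi_i(s^{(l)})\big)\big|,
\end{equation}
where the $s^{(l)}\in R$ are the parameters of the points.

Let $\mu_1\ge\mu_2\ge\cdots$ list the numbers $w_J^a(w_J')^b$, for integers $a,b\ge0$. Expand each $\psi_i$ about a corner of $R$ as a polynomial of degree less than $n$ plus a remainder $O_k(w_J^n)$, and note that $w_J^n\le\mu_n$. Now expand the determinant by multilinearity in the rows. Terms with a repeated monomial vanish, so the determinant in \eqref{D1} is $\lsm_k\mu_1\cdots\mu_n$.

Put $\alpha=\log(1/w_J)$ and $\beta=\log(1/w_J')$, both of which are $O(\log Q)$. Comparing with the area of a triangle, at most $(\lambda+\alpha+\beta)^2/(2\alpha\beta)$ pairs satisfy $a\alpha+b\beta\le\lambda$. Hence $\log(1/\mu_i)\ge\sqrt{2\alpha\beta i}-\alpha-\beta$. Summing over $i\le n$ and using $\sqrt{2n}=k\sqrt d+O(1)$, we get
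\[
\log|D|\le kn\Big(\log H-\frac23\sqrt{d\alpha\beta}\Big)+O(n\log Q)+O_k(1).
\]
By \eqref{threshold} the first term is at most $-\eta kn\log Q$. Taking $k$ large in terms of $\eta$, and then $Q$ large, contradicts $|D|\gtrsim_k1$.
\end{proof}

The second estimate counts the points on a curve.

\begin{lemma}\label{curve}
Let $E\subset\Z^3$ be a finite set, not contained in a plane, such that every tetrahedron with vertices in $E$ has volume at most $W$. Then $W\ge1/6$, and an irreducible curve of degree $\delta\ge3$ contains $O_{\delta,\eps}(W^{1/4+\eps})$ points of $E$.
\end{lemma}

\begin{proof}
The first claim is clear. With respect to a tetrahedron of largest volume, every point of $E$ has barycentric coordinates in $[-1,1]$. Thus the convex hull $K$ of $E-E$ has volume $\lsm W$. Its successive minima satisfy $\lambda_1\le\lambda_2\le\lambda_3\le1$. By Minkowski's second theorem and the existence of reduced bases (see \cite[Chapter VIII]{Cas}), there is a basis of $\Z^3$ in which the integer points of $K$ have coordinates $|n_i|\le B_i$, where $B_i\sim1/\lambda_i$ and
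\[
B_1\ge B_2\ge B_3\ge1,\qquad B_1B_2B_3\lsm W.
\]
Place the origin at a point of $E$. By Proposition \ref{pila}, the curve contains $O(B_1^{1/3+\eps})$ points of $E$. It is not a line, so one of $n_2,n_3$ is nonconstant on it and takes each value at most $\delta$ times. This gives the bound $O(B_2)$ as well. Finally, $\min\{B_1^{1/3},B_2\}\le(B_1B_2)^{1/4}$.
\end{proof}

The sets $S(R)$ may well be coplanar, in which case Lemma \ref{curve} says nothing. We avoid this by stopping the subdivision as soon as coplanarity occurs.

\begin{proposition}\label{piece}
Let $d=3$ and suppose that $X$ contains finitely many parabolas defined over $\Q$. Let $S$ be a piece and let $J\ge1$ be as in Lemma \ref{det}. Then the number of points of $S$ on no line in $X$ is
\begin{equation}\label{piecebound}
\lsm Q^{\eta}\Big(Q^{1/2}+V^{1/4}\sigma\,w_J^{-1/4}(w_J')^{-3/4}\Big).
\end{equation}
\end{proposition}

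\begin{proof}
By Proposition \ref{pila}, the parabolas defined over $\Q$ contain $O(Q^{1/2+\eta})$ points of $S$ in all. The same bound holds for the points off lines in any one plane section of $X$. We may therefore assume that $S$ is not coplanar.

Let $R$ have generation $j$. Four points $x^{(l)}\in S(R)$ span a tetrahedron of volume
\begin{equation}\label{tetra}
\tfrac16\big|\det(1,x^{(l)})\big|\lsm V\,\big|\det\big(1,s_1^{(l)},s_2^{(l)},\phi(s^{(l)})\big)\big|\lsm Vw_j^3w_j'.
\end{equation}
The last step follows on subtracting from $s_1,s_2$ their values at a corner of $R$, and from $\phi$ its linear Taylor polynomial there.

Call a rectangle $R$ of generation $1\le j\le J$ \emph{terminal} if its parent $\hat R$ has $S(\hat R)$ not coplanar, and either $S(R)$ is coplanar or $j=J$. The terminal rectangles cover $R_0$. For each of them $S(R)$ lies on a curve in $X$ of degree $O_\eta(1)$, which is either a plane section or the curve of Lemma \ref{det}.

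Consider its irreducible components. Lines are not being counted, and parabolas over $\Q$ have been dealt with. A conic not defined over $\Q$ has at most four rational points, and every other conic contributes $O(Q^\eta)$ by Proposition \ref{conic}. To the components of degree at least three we apply Lemma \ref{curve} with $E=S(\hat R)$. By \eqref{tetra} we can take $W\sim Vw_j^3w_j'$, and then $W\gtrsim1$. So $R$ contributes $\lsm Q^\eta(Vw_j^3w_j')^{1/4}$, and the total is
\[
\lsm Q^\eta\sum_{j=1}^J\frac{\sigma}{w_jw_j'}\,(Vw_j^3w_j')^{1/4}
=Q^\eta V^{1/4}\sigma\sum_{j=1}^Jw_j^{-1/4}(w_j')^{-3/4}.
\]
The terms of this sum grow geometrically, and \eqref{piecebound} follows.
\end{proof}

\section{$C$ nonsingular}\label{smooth}

We begin with a reduction which will also be used in the next section. As $|x|\to\infty$ on $X(\R)$, the points $(1:x)$ accumulate only on the compact set $C(\R)$. It therefore suffices to count the integer points for which $(1:x)$ lies in a small neighbourhood of a given $P\in C(\R)$ and $Q/2<|x|\le Q$, where $Q\le 2B$ is a large power of $2$. We choose coordinates with $P=(1:0:0)$, so that $|y_1|\sim Q$ and $|t|\sim1/Q$.

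Let $P$ be a nonsingular point of $C$. We may assume that $\partial_vg(0)\ne0$, and then $\X$ is an analytic graph $v=\phi(u,t)$ near $P$. Our points thus form a piece with
\[
(s_1,s_2)=(u,t),\qquad\rho=1,\qquad\sigma\sim Q^{-1},\qquad H=Q,\qquad V=Q^4.
\]
For small $\eps>0$, choose $J$ with $w_J\sim Q^{-9/(4d)-\eps}$. Then $w_J'=\sigma$, and \eqref{threshold} holds for all sufficiently small $\eta$. There are $1/w_J$ rectangles of generation $J$.

If $C$ is nonsingular, then $f$ is absolutely irreducible, and Lemma \ref{det} now gives the first assertion of Theorem \ref{high}. The second follows on applying Proposition \ref{pila} to the components of degree at least $d-1$.

Now let $d=3$. Whenever Proposition \ref{piece} applies, it bounds the number of our points off lines by
\begin{equation}\label{smoothbound}
Q^{\eta}\big(Q^{1/2}+Q\cdot Q^{-1}\cdot Q^{3/16+\eps/4}\cdot Q^{3/4}\big)\lsm Q^{15/16+\eps}.
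\end{equation}
Suppose that $C$ is nonsingular and that $X$ contains finitely many lines. Then the proposition does apply, by Lemma \ref{geometry}(iii). Summing over $Q$ proves part (a) of Theorem \ref{main}, and the lines add $O(B)$ points.

By Lemma \ref{geometry}(i), the only other possibility is a cone $f(x)=F(x-a)$, for which $N^\circ(B)=0$. A generator through a rational point of $C$ of height $T$ contains $O(B/T)$ points counted by $N(B)$, apart from the vertex. Since $C$ has $O(T^{2/3+\eps})$ rational points of height at most $T$ \cite[Theorem 3]{HB02}, we again get $N(B)\lsm B$.

\section{$\X$ nonsingular along $C$, $h(C)\le6/5$}\label{mild}

Here $f$ is absolutely irreducible, since two components of $\X$ would meet at infinity. We may assume that $C$ is singular, and then Lemma \ref{geometry} shows that $X$ contains finitely many lines and finitely many parabolas over $\Q$. Near nonsingular points of $C$ we have \eqref{smoothbound}.

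Let $P\in C(\R)$ be a node or a cusp, and choose real coordinates as in \eqref{principal}. As $P$ is nonsingular on $\X$, the coefficient of $t$ in $g$ is nonzero. Giving $t$ the weight one and dividing by a constant, we have
\[
g_\rho(t,u,v):=\rho^{-1}g(\rho t,\rho^{\kappa_1}u,\rho^{\kappa_2}v)\longrightarrow g_0(t,u,v):=t+p(u,v)
\]
as $\rho\to0$. In fact $g_\rho$ is a polynomial in $t,u,v$ and $\rho^{1/6}$.

We decompose dyadically with respect to
\[
\|(t,u,v)\|=\max\{|t|,|u|^{1/\kappa_1},|v|^{1/\kappa_2}\}.
\]
Let $\rho$ be a power of $2$, and consider those of our points with $\rho/2<\|(t,u,v)\|\le\rho$. Then $Q^{-1}\lsm\rho\le\rho_0$, where $\rho_0$ is as small as we please if the neighbourhood of $P$ is small. The rescaled points \eqref{rescale} are zeros of $g_\rho$ in the compact shell $\Sigma=\{1/2\le\|\cdot\|\le1\}$. Their first coordinate has size $\sim\sigma$, where we take
\[
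\sigma\sim(Q\rho)^{-1},\qquad\sigma\le1.
\]

We claim that they form $O(1)$ pieces. Let $\xi\in\Sigma$ be a zero of $g_0$. If $t(\xi)=0$, then $(u,v)\ne(0,0)$ at $\xi$, so $\nabla p\ne0$ there. Near $\xi$ we solve $g_\rho=0$ for $u$ or $v$, and take the rescaled $t$ as the parameter $s_2$, which may be restricted to $|s_2|\lsm\sigma$. If $t(\xi)\ne0$, we solve for $t$ instead, using $\partial_tg_0=1$. A small neighbourhood of such a $\xi$ contains none of our points unless $\sigma\gtrsim1$, so the condition on the second side of $R_0$ holds here too. In both cases the implicit function theorem gives bounds for $\phi$ which are uniform for small $\rho$. Finitely many of these neighbourhoods cover the zeros of $g_0$ in $\Sigma$, and hence those of $g_\rho$ for $\rho\le\rho_0$. This proves the claim.

Choose $J$ with $w_J\sim H^{-\sqrt3/2}Q^{-2\eta}$. Since $w_J'\le w_J$, condition \eqref{threshold} holds. Moreover,
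\[
\sigma\,w_J^{-1/4}(w_J')^{-3/4}=\max\big\{\sigma/w_J,\ (\sigma/w_J)^{1/4}\big\}.
\]
Write $\rho\sim Q^{-r}$ with $0\le r\le1$. By \eqref{HV} and Proposition \ref{piece}, each piece has $\lsm Q^{1/2+\eta}+Q^{\theta(r)+3\eta}$ points off lines, where
\[
\theta(r)=1-\frac{(1+\kappa)r}{4}+\max\Big\{e(r),\frac{e(r)}4\Big\},\qquad
e(r)=r-1+\frac{\sqrt3}{2}\Big(1-\frac{2+3\kappa}{9}\,r\Big).
\]
The function $\theta$ is convex, so its maximum is one of
\begin{equation}\label{ends}
\theta(0)=\frac{6+\sqrt3}{8}=0.9665\ldots,\qquad
\theta(1)=\frac{3-\kappa}{4}+\frac{\sqrt3\,(7-3\kappa)}{18}.
\end{equation}
The hypothesis $h(C)\le6/5$ means that $\kappa\ge5/6$, whence
\[
\theta(1)\le\frac{13}{24}+\frac{\sqrt3}{4}=0.9746\ldots<\frac{39}{40}.
\]
We take $\eta$ small and sum over the $O(\log Q)$ values of $\rho$, and then over $Q$. This proves part (b) of Theorem \ref{main}. The lines add $O(B)$ points, so \eqref{dg} holds in this case as well.

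\section{$\X$ singular at a rational point of $C$}\label{singular}

From now on we assume that $f$ is absolutely irreducible. Otherwise $X$ is a union of three conjugate planes, its rational points are collinear, and $N(B)\lsm B$.

Moving the singular point to $(0:0:1)\in C$, we have
\[
f=x_3A(x_1,x_2)+G(x_1,x_2),
\]
where $A$ and $G$ are coprime. Since $X$ is not a cylinder, $A\ne0$.

\subsection{Case $A$ nonconstant}
We may assume that $A$ involves $x_2$. Eliminating $x_2$ gives $U_1A+U_2G=\Delta(x_1)$, with $U_1,U_2\in\Z[x_1,x_2]$ and $0\ne\Delta\in\Z[x_1]$. At an integer point of $X$, the number $A(x_1,x_2)$ divides $G(x_1,x_2)$ and hence $\Delta(x_1)$.

For all but finitely many $x_1$, we have $\Delta(x_1)\ne0$ and $A(x_1,\cdot)$ is nonconstant. There are then $O(B^\eps)$ possible values of $A(x_1,x_2)$, all nonzero, and each gives at most two points. Each remaining $x_1$ gives a plane curve, with $O(B)$ points. This proves \eqref{dg}.

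\subsection{Case $A$ constant}
Now $G$ is cubic, and a point is determined by a pair $(x_1,x_2)\in[-B,B]^2$ with $|G|\lsm B$. By Davenport's principle \cite{Dav}, the number of such pairs is the area of this region plus $O(B)$. To bound the area we use the elementary estimate
\begin{equation}\label{sublevel}
\big|\{z\in\R:\ |az^2+b|\le M\}\big|\lsm\frac{M}{|a|^{1/2}(M+|b|)^{1/2}}\le\Big(\frac{M}{|a|}\Big)^{1/2}.
\end{equation}

Suppose that the leading form of $G$ is not a multiple of a cube. It then has a simple real linear factor, which we take to be $x_1$ after a real linear change. Then $G$ is quadratic in $x_2$, with leading coefficient $cx_1+c'$, where $c\ne0$. By \eqref{sublevel} the area is
\[
\lsm\int_{|x_1|\lsm B}\Big(\frac{B}{|cx_1+c'|}\Big)^{1/2}dx_1\lsm B.
\]

Otherwise the leading form is $cx_1^3$, after a change in $\mathrm{GL}_2(\Z)$. If $x_2^2$ occurs in $G$, we complete the square, and \eqref{sublevel} bounds the area by a constant times $\int B(B+|x_1|^3)^{-1/2}dx_1\lsm B^{5/6}$. If $x_2^2$ does not occur but $x_1x_2$ does, the section at $x_1$ has length $\lsm B/(1+|x_1|)$, and the area is $\lsm B\log B$. If neither occurs, $X$ is a cylinder. Thus \eqref{dg} holds.

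\section{$\X$ nonsingular at every rational point of $C$}\label{reducible}

If $F$ is absolutely irreducible, then $C$ has at most one singular point, which is a rational node or cusp. So $\X$ is nonsingular along $C$, and Sections \ref{smooth} and \ref{mild} apply. If not, then either $F$ has a rational linear factor, or $C$ consists of three conjugate lines.

\subsection{Case of a rational linear factor}
We may assume that $x_1$ divides $F$. By Lemma \ref{geometry}(i) and (ii), all but finitely many of the planes $x_1=k$ meet $X$ in an irreducible conic which is not a parabola. Each such plane contributes $O(B^\eps)$ points, by Proposition \ref{conic}, and each exceptional plane contributes $O(B)$. Summing over $|k|\le B$ gives \eqref{dg}.

\subsection{Case of three concurrent conjugate lines}
Their common point is rational, so we may assume that $F=F(x_1,x_2)$ is an irreducible binary cubic form. This point is nonsingular on $\X$, so
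\[
f=cx_3^2+x_3L(x_1,x_2)+G(x_1,x_2),
\]
with $c\ne0$, $\deg L\le1$ and $F$ the leading form of $G$. At a point counted by $N(B)$,
\[
\Delta(x_1,x_2):=L^2-4cG=(2cx_3+L)^2\lsm B^2,
\]
and hence $|F(x_1,x_2)|\lsm B^2$. As $F$ has distinct roots, for each $x_1$ this confines $x_2$ to at most three intervals of length
\[
Y\sim\min\{B^{2/3},B^2/x_1^2\}\gtrsim1.
\]

For every prime $p$ larger than a constant depending on $f$, the polynomial $\Delta(x_1,\cdot)$ is a cubic modulo $p$. By Weil's bound for character sums, it is a quadratic nonresidue on at least $p/3$ residue classes. A set of integers in an interval of length $Y$ which omits so many classes for all large $p$ has $O(Y^{1/2}\log(2+Y))$ elements, by the large sieve (see \cite[Chapters 7 and 11]{IK}). Therefore
\[
N(B)\lsm\log B\sum_{|x_1|\le B}\min\{B^{1/3},B/|x_1|\}\lsm B(\log B)^2.
\]

\subsection{Case of a conjugate triangle}
Here $h(C)=1$. If $\X$ is nonsingular along $C$, we apply Section \ref{mild}. Otherwise $\X$ is singular at one vertex of the triangle, and by conjugation at all three.

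Write $F=c\,\xi_1\xi_2\xi_3$, where the $\xi_i$ are conjugate, linearly independent linear forms, and $\xi_1$ has coefficients in the ring of integers of a cubic field $K$. The quadratic part $F_2$ of $f$ vanishes at the vertices, so it is a combination of $\xi_2\xi_3$, $\xi_1\xi_3$ and $\xi_1\xi_2$. Hence $F_2=a\cdot\nabla F$ for a unique vector $a$, which is rational by its uniqueness. It follows that
\[
f(x)=F(x+a)+O(1+|x|).
\]

Let $m$ be a common denominator for $a$. A point $x$ counted by $N(B)$ is determined by the algebraic integer $m\xi_1(x+a)$, whose norm and conjugates are all $O(B)$. There are $O(B)$ ideals of $K$ with norm $O(B)$. By the unit theorem, each has $O((\log B)^2)$ generators with all conjugates $O(B)$. So $N(B)\lsm B(\log B)^2$, and the proof of Theorem \ref{main} is complete, subject to Lemma \ref{geometry}.

\section{A relation between the curve at infinity and the curves of low degree}

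\begin{proof}[Proof of Lemma \ref{geometry}]
(i) We use the classification of absolutely irreducible cubic surfaces (see \cite{BW}). Such a surface is singular along a unique line, or is a cone over a nonsingular cubic curve, or contains at most $27$ lines. A singular line would be defined over $\Q$ and would have a rational point at infinity, contrary to hypothesis. In the second case the vertex is the only singular point. It is therefore rational, so it is a point $a\in\Q^3$ not at infinity. Then $f(x)=F(x-a)$, and $C$ is the base of the cone.

(ii) Write $F=x_1G$. The quadratic part in question is
\[
kG(0,x_2,x_3)+F_2(0,x_2,x_3),
\]
and its discriminant has degree at most two in $k$. Suppose that the discriminant vanishes identically. Then $G(0,\cdot,\cdot)$ and $F_2(0,\cdot,\cdot)$ are multiples of the square of a single rational linear form, which we may take to be $x_2$. Thus none of $x_3^3$, $x_1x_3^2$, $x_2x_3^2$, $x_3^2$ occurs in $f$. This makes $(0:0:1)\in C$ singular on $\X$, a contradiction.

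(iii) The plane of a parabola defined over $\Q$ meets $\X$ in the parabola and a rational line $\ell$. There are finitely many possible $\ell$, so we may fix it. If $\ell$ lies at infinity, then part (ii) leaves at most two planes.

Otherwise let $P$ be the point at infinity of $\ell$. The plane is determined by its line at infinity $\lambda$, which passes through $P$. Either $\lambda$ is a component of $C$, or it cuts out the divisor $P+2P'$ on $C$, where $P'$ is the point at infinity of the parabola. If $P'\ne P$, then $P'$ is a singular point of $C$ or $\lambda$ is tangent to $C$ there. As $C$ is reduced, this happens for only finitely many lines through $P$. If $P'=P$, then $\lambda$ belongs to the tangent cone at $P$, because $P$ is not a triple point. So there are finitely many $\lambda$ in all.
\end{proof}

Formula \eqref{ends} explains the division into cases. The exponent $\theta(1)$ increases with the homogeneous distance $1/\kappa$. It is less than $1$ at a node or a cusp, but greater than $1$ at the values $4/3$ and $3/2$. These occur only when $C$ contains a line, which is what made the arguments of Section \ref{reducible} possible. A cuspidal curve is irreducible, and there the rescaling is needed. With $\rho=1$ throughout, the region near the cusp, of area about $Q^{-5/6}$, would be covered by $Q^{\sqrt3-5/6}$ squares of side $Q^{-\sqrt3/2}$. Our bound for each would be $Q^{1-\sqrt3/2}$, giving the exponent $1/6+\sqrt3/2>1$.

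Finally, the dependence on $f$ enters through the smallness of $\sigma$. For an equation such as $F(x)=N$ with $N\sim B^3$, the points of height $B$ need not lie near the curve at infinity, and the present method gives no gain.

\end{document}
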